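\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\Fq}{\mathbb{F}_q}
\newcommand{\nc}{\mathbb{C}}
\newcommand{\nz}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\Pri}{\mathcal{P}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\Disc}{\operatorname{Disc}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\Fr}{\operatorname{Fr}}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lm}[thm]{Lemma}
\newtheorem{crl}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{quest}[thm]{Question}
\theoremstyle{definition}
\newtheorem{df}{Definition}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}

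\begin{document}

\title{Fox--Neuwirth cells and moments of $L$-functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Moment Conjecture of Conrey, Farmer, Keating, Rubinstein,
and Snaith for power residue symbols of any order over $\Fq(t)$, with
squarefree or with prime conductor. The field is fixed, and large in
terms of the number of $L$-factors. For conductors of norm $X$, the
error is $X^{3/4+\epsilon}$, or $X^{5/6+\epsilon}$ if the order is
divisible by three. For quadratic characters of squarefree conductor,
where the main term was known, the exponent $3/4$ is the best possible.
The proof reads a bar construction off the Fox--Neuwirth cells of a
partially compactified configuration space and filters it by Lyndon
words.
\end{abstract}

\maketitle

In his work on Deligne's Conjecture, A.~Voronov \cite{vor} obtained the
relations of a $B_\infty$-algebra from configurations of points on one,
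two, and three vertical lines in a compactified configuration space.
Points on one line form a word, two lines give a product of words, three
lines give its associativity, and the strata that are not needed are
sent to zero. Here we apply this idea, with local coefficients, to a
problem in number theory.

We begin with the problem. Let $\chi$ be a character of $\Fq^\times$ of
order $m\ge2$, with $\chi(0)=0$. For monic $D,f\in\Fq[t]$ put
$\Res(f,D)=\prod_{f(\alpha)=0}D(\alpha)$ and
\[
\chi_D(f)=\chi(\Res(f,D)),\qquad
L(z,\chi_D)=\sum_{f\text{ monic}}\chi_D(f)z^{\deg f}.
\]
Thus $\chi_D$ is the $m$th power residue symbol, and $z=q^{-1/2}$ is the
central point. Fix nontrivial powers $\chi_j=\chi^{e_j}$,
$1\le j\le r$. Let $\DD_n$ be either the set $\HH_n$ of squarefree, or
the set $\Pri_n$ of irreducible, monic polynomials of degree $n\ge1$.
The problem is to evaluate the \emph{moment}
$\sum_{D\in\DD_n}\prod_jL(z_j,\chi_{j,D})$ for fixed $q$ as
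$n\to\infty$.

For $D\in\HH_n$, the function $L(z,\chi_{j,D})$ is a polynomial of
degree $n-1$. If $w_j(D)$ is its leading coefficient, the functional
equation reads
\begin{equation}\label{fe}
L(z,\chi_{j,D})=w_j(D)\,\gamma_j(n;z)\,L(1/qz,\bar\chi_{j,D}).
\end{equation}
Here $\gamma_j=z^{n-1}$ if $\chi_j^n\ne1$, and
$\gamma_j=z^{n-1}(1-1/z)/(1-1/qz)$ otherwise. For
$J\subset\{1,\dots,r\}$, write $\chi_J$, $w_J$, and $z_J$ for the
products over $j\in J$. Call $J$ \emph{admissible} for $\Pri_n$ if
$\chi_J^2=1$. Call it admissible for $\HH_n$ if $\abs J$ is even and
$\chi_J=1$, or $\abs J$ is odd and $\chi_J$ has order two. For
admissible $J$, the function $w_J$ takes a single value $w_J(n)$ on
$\DD_n$, see Lemma~\ref{root}.

Consider the product over monic irreducible polynomials
\[
\EE(z)=\prod_\pi\Bigl(1+\delta_\pi
\sum_{\substack{0\ne d\in\nz_{\ge0}^r\\ m\mid\sum e_jd_j}}\
\prod_jz_j^{d_j\deg\pi}\Bigr),
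\]
where $\delta_\pi=(1+q^{-\deg\pi})^{-1}$ for $\HH_n$ and $\delta_\pi=1$
for $\Pri_n$. Its factors have no linear terms. Extracting the zeta
factors that come from the quadratic terms, one sees that $\EE$ times
$\prod(1-qz_iz_j)$, over $i\le j$ with $m\mid e_i+e_j$, is holomorphic
for $\abs{z_j}<q^{-1/3}$. Let $\EE_J$ be obtained from $\EE$ by replacing
$(z_j,e_j)$ with $(1/qz_j,-e_j)$ for $j\in J$, and set
\[
M_J(n;z)=w_J(n)\,\EE_J(z)\prod_{j\in J}\gamma_j(n;z_j),\qquad
M(n;z)=\sum_{J\text{ admissible}}M_J(n;z).
\]
The recipe of Conrey, Farmer, Keating, Rubinstein, and Snaith
\cite{cfkrs} keeps exactly these terms.

\begin{conj}[Moment Conjecture]
For $\abs{z_1}=\dots=\abs{z_r}=q^{-1/2}$, the mean of
$\prod_jL(z_j,\chi_{j,D})$ over $\DD_n$ is $M(n;z)+o(1)$.
\end{conj}

For $m=2$ the conjecture was written out by Andrade and Keating
\cite{ak2} for $\HH_n$, and by Andrade, Jung, and Shamesaldeen
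\cite{ajs} for $\Pri_n$. To our knowledge, its status for fixed $q$ is
as follows.

\begin{itemize}
\item
For $m=2$ and $\HH_n$, analytic methods reach the fourth moment, see
Florea \cite{florea}. Bergstr\"om, Diaconu, Petersen, and Westerland
\cite{bdpw}, together with Miller, Patzt, Petersen, and Randal-Williams
\cite{mpprw}, obtained all moments for odd $n$ and large $q$. Their
error term has the form $C^nq^{\theta n}$, where $\theta$ comes from a
range of homological stability and is $23/24$ in the version known to
us. Diaconu \cite{diaconu} found a term of size $q^{3n/4}$ in the third
moment. Diaconu and Twiss \cite{dt} conjecture that this is the size of
the next term in the higher moments as well.

\item
For $m=2$ and $\Pri_n$, the first moment and the leading terms of the
second were found by Andrade and Keating \cite{ak1} and by Bui and
Florea \cite{bf}. We know of no asymptotic formula for $r\ge3$.

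\item
For $m\ge3$, only moments of low order have been evaluated, see for
example David, Florea, and Lal\'in \cite{dfl}.
\end{itemize}

We treat all these cases at once.

\begin{thm}\label{main}
Let $\theta=3/4$ if $3\nmid m$ and $\theta=5/6$ if $3\mid m$. Suppose
that $q^{1-\theta}>2^{r+3}$. Then $M(n;z)$ is holomorphic near the torus
$\abs{z_j}=q^{-1/2}$. Uniformly on this torus, for $\DD_n=\HH_n$ and for
$\DD_n=\Pri_n$,
\[
\sum_{D\in\DD_n}\prod_{j=1}^rL(z_j,\chi_{j,D})
=\abs{\DD_n}\,M(n;z)+O_{q,r}\bigl(2^{(r+3)n}q^{\theta n}\bigr).
\]
\end{thm}

The error is $O(q^{(\theta+\epsilon)n})$ as soon as
$q^\epsilon\ge2^{r+3}$. By Diaconu's theorem, $3/4$ cannot be lowered
for $m=2$. We prove nothing when $q$ is small compared with $r$.

The moment is a trace of Frobenius on the cohomology of a configuration
space, and each $M_J$ comes from cohomology near the top degree. We make
one puncture in the line for each such term and allow one point to
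collide with it. At the collision we keep only the part of the
coefficients that belongs to $J$. The Fox--Neuwirth complex of the
resulting space is a bar construction, and we show that it has no
homology above degree $2\theta n+O(1)$. On the arithmetic side, the
added boundary multiplies the generating series of the moments by a
polynomial matrix. This continues the series meromorphically.

\begin{rem}
Several tools are borrowed. The cells go back to Fox and Neuwirth
\cite{fn} and Fuks \cite{fuks}. Their relation to quantum shuffle
algebras, and its use in counting over $\Fq$, are due to Ellenberg,
Tran, and Westerland \cite{etw}. Hoang \cite{hoang} extended this to
punctured planes, and Ma \cite{ma} applied vanishing lines of this kind
to Gauss sums. Lyndon words are a standard tool for quantum shuffles and
triangular braidings \cite{leclerc,ufer}. The complex $\Xi$ of
Section~\ref{xi} is Beilinson's maximal extension \cite{beil}. Primes
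are detected by exterior powers of the permutation representation, as in
Sawin \cite{sawin}. Reading main terms off polar divisors is the method
of multiple Dirichlet series \cite{dgh}. What we add is the partial
compactification that removes all the main terms at once, and the
vanishing theorem for it.
\end{rem}

We use the following \emph{conventions}. Let $R$ be the ring of Witt
vectors of $\Fq$ and $K$ its fraction field. Fix an embedding
$\bar K\subset\nc$ and a lift $\Fr\in\operatorname{Gal}(\bar K/K)$ of the
geometric Frobenius. Sheaves have coefficients in
$\kk=\bar{\mathbb Q}_\ell\cong\nc$, where $\ell\nmid q$. For a power
$\lambda$ of $\chi$ and an invertible function $f$, the symbol
$\lambda(f)$ also denotes the corresponding Kummer sheaf. Constants $C$
do not depend on $n$. The hypothesis of Theorem~\ref{main} is in force
throughout, and $\sigma=2\theta-1$, which is $1/2$ or $2/3$.

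\section{The configuration spaces}

\subsection{Sheaves on the open part}

\subsubsection{Letters and punctures}
Let $\zeta_j\ne1$ be the monodromy of $\chi_j(t)$ around $0$, and put
$\zeta_0=1$. A \emph{letter} is a subset $a\subset\{0,1,\dots,r\}$.
Order the letters totally, so that $a\subsetneq b$ implies $a>b$. Set
\[
\omega_a=-\prod_{j\in a}(-\zeta_j),
\]
and call $a$ \emph{critical} if $\omega_a=-1$. Let $a_1>\dots>a_N$ be the
critical letters. The map $a\mapsto a\setminus\{0\}$ is a bijection from
them to the sets admissible for $\Pri_n$. Those not containing $0$ are
the sets admissible for $\HH_n$. In particular $1\le N\le2^r<q$.

Choose $P=\{p_*,p_1,\dots,p_N\}\subset R$ with distinct residues in
$\Fq$. Let $C_n$ be the $R$-scheme of monic squarefree polynomials of
degree $n$ that do not vanish on $P$. For $1\le j\le r$, call $p_*$ and
the $p_k$ with $j\in a_k$ the \emph{$*$-points for $j$}. The other
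points of $P$, the point $\infty$, and the roots of $D\in C_n$ are the
\emph{$!$-points}.

\subsubsection{The sheaves}
A \emph{type} $\tau$ assigns to each $p\in P$ an exponent
$\nu_p\in\nz/m$ and a power $\lambda_p$ of $\chi$. Write
$E=\prod_p(t-p)^{\nu_p}$. For $D\in C_n$ and $j\ge1$, extend the sheaf
$\chi_j(DE)$ to $\PP^1$, by zero at the $!$-points and by the derived
direct image at the $*$-points. At the roots of $D$ the two extensions
agree. Points of both kinds are present, so $H^0$ and $H^2$ vanish. Let
$V_j$ be $H^1$, of dimension $n+N$.

The ramification is tame along a divisor \'etale over $C_n$. Hence the
$V_j$ form a lisse sheaf on $C_n$, compatibly with base change
\cite[Th.\ finitude, Appendice]{sga45}. Let $V_0$ be the permutation
sheaf on the roots of $D$, and put
\[
L_\tau=\bigotimes_{p\in P}\lambda_p(D(p))\otimes
\bigotimes_{j=0}^r\Lambda^\bullet V_j .
\]
It is graded by the exterior degrees $d=(d_0,\dots,d_r)$. Its traces are
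recorded by the series
\[
Z_\tau=\sum_{n\ge0}u^n\sum_{D\in C_n(\Fq)}\ \prod_p\lambda_p(D(p))
\prod_{j=0}^r\det(1-z_j\Fr\mid V_j).
\]
The factor for $j=0$ is $\prod_{\pi\mid D}(1-z_0^{\deg\pi})$. If $j\ge1$,
every $\nu_p$ is $0$ or $1$, and $DE\ne1$, then the trace formula gives
\begin{equation}\label{det}
\det(1-z\Fr\mid V_j)=L(z,\chi_{j,DE})
\prod_{p\in P}\bigl(1-q_{p,j}\,\chi_j(D(p)E(p))\,z\bigr).
\end{equation}
Here $q_{p,j}$ is $q$ at a $*$-point and $1$ at a $!$-point.

\subsection{Collision with a puncture}\label{collision}
Let $p=p_k$ and $E_p=E/(t-p)^{\nu_p}$. Let $F$ be the function field of
$C_{n-1,K}$ and $D_1$ the generic polynomial over it. Restrict the
sheaves to the $F((\epsilon))$-point $D=(t-p-\epsilon)D_1$. Let $V_j'$ be
the space attached to $D_1$, with $\nu_p$ increased by one.

\begin{lm}\label{vc}
For $j\ge1$ there is an exact sequence of Galois modules
\begin{align*}
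&0\to V_j'\to V_j\to W_j\to0&&\text{if $j\notin a_k$},\\
&0\to W_j\to V_j\to V_j'\to0&&\text{if $j\in a_k$}.
\end{align*}
Here $W_j$ is $\chi_j(D_1(p)E_p(p))$ tensored with a character of the
Galois group of $K((\epsilon))$ that depends only on $j$, $k$, and
$\nu_p$.
\end{lm}

\begin{proof}
Let $j\notin a_k$. On $\PP^1$ over $F[[\epsilon]]$, extend $\chi_j(DE)$ by
zero along $t=p$ and $t=p+\epsilon$, and as before elsewhere. The special
fiber computes $V_j'$. The only vanishing cycles are at $t=p$, in degree
one. Their exact sequence is the first one above, and $\dim W_j=1$ by
the ranks.

Near $t=p$ our sheaf is the lisse sheaf $\chi_j(D_1E_p)$ tensored with
the extension by zero of $\chi_j((t-p)^{\nu_p}(t-p-\epsilon))$. The latter
is defined over $K[[\epsilon]]$, and vanishing cycles commute with change
of trait \cite[Th.\ finitude, 3.7]{sga45}. This gives $W_j$.

For $j\in a_k$, apply the same argument to $\bar\chi_j$ with $!$ and $*$
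interchanged, and use Poincar\'e duality.
\end{proof}

For $j=0$ we simply have $V_0=V_0'\oplus W_0$ with $W_0$ trivial. Define
$L^{(k)}\subset L_\tau$ by replacing each factor $\Lambda^\bullet V_j$
with
\[
\Lambda^\bullet V_j'\quad\text{if $j\notin a_k$},\qquad
W_j\wedge\Lambda^\bullet V_j\cong W_j\otimes\Lambda^\bullet V_j'
\quad\text{if $j\in a_k$}.
\]
Let $\tau^k$ be the type obtained from $\tau$ by increasing $\nu_p$ by
one and multiplying $\lambda_p$ by $\chi_{a_k\setminus\{0\}}$. By
Lemma~\ref{vc},
\begin{equation}\label{kappa}
L^{(k)}\cong L_{\tau^k}\otimes\kappa_k(\tau),
\end{equation}
where $\kappa_k(\tau)$ is a character of the Galois group of
$K((\epsilon))$ that is \emph{independent of $n$}. The isomorphism shifts
$d_j$ by one for $j\in a_k$.

\begin{df}
The index $k$ is \emph{resonant} for $\tau$ if $\kappa_k(\tau)$ is
unramified at $\epsilon=0$, and hence is a character of
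$\operatorname{Gal}(\bar K/K)$. This condition depends only on
$\nu_{p_k}$ and $\lambda_{p_k}$.
\end{df}

\subsection{The partial compactification}
Remove $p_*$ from $\nc$, and replace each $p_k$ by its circle of tangent
directions. Let $\widetilde C_n$ be the space of unordered configurations
of $n$ points of this surface with at most one point on each circle. It
is a manifold with corners with interior $C_n(\nc)$, so $L_\tau$ extends
to it as a local system.

Along the face where the $k$th circle is occupied we have the local
subsystem $L^{(k)}$. The monodromy around that circle acts on it by a
scalar, which is $1$ exactly when $k$ is resonant. Let
$\LL\subset L_\tau$ be the subsheaf whose stalk is
$\bigcap_{k\in S}L^{(k)}$ where the set of occupied circles is $S$.

Call the direction $-1$ on each circle \emph{forbidden}. Let
$B_n\subset\widetilde C_n$ be the open set of configurations that avoid
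the forbidden directions.

\begin{thm}\label{vanishing}
We have $H^i_c(B_n,\LL)=0$ for $i>(1+\sigma)n+2^{r+1}$. The total
dimension of $H_c^\bullet(B_n,\LL)$ is at most $C2^{(r+2)n}$.
\end{thm}

The next section is devoted to the proof.

\section{The Fox--Neuwirth complex}

\subsection{Cells and their incidences}

\subsubsection{Slits}\label{slits}
Apply a compactly supported diffeomorphism of the plane that takes $p_k$
to $(0,k)$ and $p_*$ to $(-1,0)$, with the forbidden directions still
pointing left. From each puncture draw a horizontal slit to the left.
Stratify $B_n$ by the numbers of points on the slits.

The cut surface is a disk with $N$ open boundary arcs. By an isotopy of
embeddings that avoids the slits, it shrinks onto
\[
H=\{x>0\}\cup I_1\cup\dots\cup I_N,\qquad
I_k=\{0\}\times(k,k+\tfrac12).
\]
A point on $I_k$ is understood to be colliding with $p_k$ along the
vertical segment between them. A stratum with $h$ points on the slits is
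the product of an open $h$-cell and the space $H(n-h)$ of configurations
of $n-h$ points in $H$ with at most one on each $I_k$. The sheaves
$\lambda_p(D(p))$ are constant on it.

\subsubsection{Cells}
Group the points with $x>0$ into \emph{columns} lying on common vertical
lines. A Fox--Neuwirth cell of $H(n)$ is given by the set $S$ of occupied
arcs and the sizes of the columns, listed from left to right. A cell
with $i$ columns has dimension $n+i$. Orient it by the abscissas of the
columns, followed by all the ordinates in the lexicographic order of the
points. The dual of $H_c^\bullet$ is computed by the cellular
Borel--Moore chains, with coefficients in the duals of the stalks of
$\LL$.

\subsubsection{Bases}
For $j\ge1$, the dual $V_j^\vee$ is a twisted first homology group in
which chains may run into the $!$-points but not into the $*$-points.
From each root and each puncture draw a ray straight down, passing to the
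right of the lower points on its vertical line. Trivialize the
coefficients from below. Let $g_x$ be this ray if $x$ is a $!$-point. If
$x$ is a $*$-point, let $g_x$ be the path that comes from $\infty$ along
the ray, goes around $x$, and returns.

The regions enclosed by these last paths are half-open annuli and
contribute no homology. What remains is a single open $2$-cell, whose
boundary contains $g_{p_*}$ with a nonzero coefficient. So the $g_x$ with
$x\ne p_*$ form a basis of $V_j^\vee$. The space $V_0^\vee$ has a basis
indexed by the roots.

A basis vector of $\bigotimes_j\Lambda^\bullet V_j^\vee$ therefore assigns
to each root $x$ a letter, namely the set of $j$ for which $g_x$ occurs.
In the same way it assigns to each $p_k$ a \emph{state}
$s_k\subset\{1,\dots,r\}$. A column, read from the bottom, becomes a word.

Roots on the slits have their rays in the left half-plane, where nothing
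crosses them. Their letters only split the chain complex into direct
summands, all of the form described below, so we ignore them for now.

\subsubsection{Crossings}\label{cross}
Suppose that a root $y$ arrives from the right on the vertical line of a
higher point $x$. Moving the ray of $x$ across $y$ gives
\[
g_x\mapsto\zeta_j^{\pm1}g_x+cg_y,\qquad g_y\mapsto g_y ,
\]
where $c$ is a scalar, zero for $j=0$. The sign of the exponent is the
same for all $j$ and will not matter. On exterior algebras we get the
following rule.

\smallskip
\noindent\textbf{(R1)} \emph{A crossing has a diagonal term, with nonzero
coefficient, in which both points keep their labels. In every other term,
some elements pass from the label of $x$ to the label of $y$.}
\smallskip

For roots $x,y$ with letters $a,b$, let $\omega(a,b)$ be the diagonal
coefficient times the sign $-1$ from the orientation. Then
$\omega(a,a)=\omega_a^{\pm1}$.

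\subsubsection{Collisions}\label{coll}
Let a root $y$ lie on $I_k$, and write $p=p_k$. Then $p$ and $y$ are
adjacent in the order of the rays. Call the merged point $p'$.

If $j\ge1$ and $j\notin a_k$, the map $V_j^\vee\to V_j'^\vee$ restricts
chains to the outside of a disk around $p$ and $y$. It sends both $g_p$
and $g_y$ to nonzero multiples of $g_{p'}$.

If $j\ge1$ and $j\in a_k$, the map $V_j'^\vee\to V_j^\vee$ sends $g_{p'}$
to the path around both points. This is a combination of $g_p$ and $g_y$
with both coefficients nonzero, because $\zeta_j\ne1$. The dual of
$W_j\wedge\Lambda^\bullet V_j\subset\Lambda^\bullet V_j$ is contraction
with a functional whose kernel is $V_j'^\vee$. This functional is nonzero
on $g_p$ and $g_y$, and zero on the other basis vectors.

Writing $y$ also for the letter of the root, we get the second rule.

\smallskip
\noindent\textbf{(R2)} \emph{The dual of $L^{(k)}\subset L_\tau$ deletes the
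root on $I_k$. If $y=a_k$, it preserves the state $s_k$, with nonzero
coefficient. In general it is zero unless $y$ and $a_k$ agree in the
element $0$, the set $y\setminus a_k$ is disjoint from $s_k$, and
$a_k\setminus y\subset s_k$. It then adds $y\setminus a_k$ to the state and
removes $a_k\setminus y$.}
\smallskip

For different $k$ these maps act on different tensor factors. Hence
$\bigcap_{k\in S}L^{(k)}$ is also the result of performing the construction
of Section~\ref{collision} successively for the elements of $S$. Its dual
has a basis of the same kind, with no letters on the arcs.

\subsubsection{The bar construction}
The chain complex of $H(n)$ thus has the basis
\begin{equation}\label{basis}
(S,s)[w_1|\dots|w_i],\qquad \abs S+\abs{w_1}+\dots+\abs{w_i}=n,
\end{equation}
where $s=(s_1,\dots,s_N)$ and the $w$'s are nonempty words.

A cell has two kinds of facets. Two adjacent columns may merge, by any
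shuffle, and the sum over shuffles defines a product on the span $A$ of
all words. Or the first column may arrive at $x=0$, with its points on
distinct vacant arcs. They then cross the higher punctures by (R1) and
are deleted by (R2). This defines a right action of $A$ on the span $Q$
of the pairs $(S,s)$.

With our orientations, the differential is the alternating sum of these
operations. The equation $\partial^2=0$ on three vertical lines says that
the product and the action are associative. So the complex is the reduced
bar construction computing $\Tor^A(Q,\kk)$. The part $\Tor_{i,n}$ of
homological degree $i$ and total length $n$ lies in cellular degree $n+i$.

\subsection{The Lyndon filtration}

\subsubsection{Lyndon words}
Order words lexicographically, a proper prefix being smaller. A
\emph{Lyndon word} is a nonempty word smaller than all its nonempty proper
suffixes. Every word $w$ is uniquely a nonincreasing product
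$l_1^{i_1}\cdots l_h^{i_h}$ of Lyndon words, with the $l$'s distinct. By
Radford's theorem \cite[Theorem 6.1]{reut}, the ordinary shuffle product of
all these factors is $i_1!\cdots i_h!\,w$ plus smaller words.

Let $v*w$ be the word whose Lyndon factors are those of $v$ and $w$
together. We need two facts.

First, every shuffle of $v$ and $w$ is at most $v*w$, and equality holds
exactly for the shuffles that merge the two lists of factors as blocks.
Indeed, all coefficients in an ordinary shuffle product are nonnegative.
So Radford's theorem gives the inequality, and bounds the number of
shuffles attaining $v*w$ by a product of binomial coefficients. The block
shuffles already account for that number.

Second, words of equal length compare as their lists of Lyndon factors do.
It suffices to show that a product $l_1l_2\cdots$ of Lyndon words smaller
than a Lyndon word $l$ is smaller than $l$. This is clear unless
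$l=l_1l'$. In that case $l_2\cdots<l<l'$ by induction.

\subsubsection{Weights}
List the Lyndon words of length at most $n$ in decreasing order. Given a
basis element \eqref{basis}, record the multiplicity of each of them among
the factors of $w_1,\dots,w_i$ and the letters $a_k$, $k\in S$. Immediately
before the entry for $a_k$, insert the number
\[
c_k=\#\bigl(\{1,\dots,r\}\setminus(a_k\cup s_k)\bigr).
\]
Call the resulting vector the \emph{weight}. Weights are compared
lexicographically.

\begin{prop}\label{filter}
The differential does not increase the weight. The terms that preserve it
are the diagonal terms of the block shuffles, and the diagonal terms in
which a first column $a_{k_1}\cdots a_{k_h}$ arrives on the arcs
$I_{k_1},\dots,I_{k_h}$, where $k_1<\dots<k_h$.
\end{prop}

\begin{proof}
1. Let a column $w$ merge with the column $v$ on its left. By (R1), letters
of $w$ can only gain elements. A letter of $v$ changes only if some letter
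of $w$ that ends up below it changes. So in a nondiagonal term, the lowest
changed letter comes from $w$, and it has become smaller in our order. The
resulting word is then smaller than the shuffle of $v$ and $w$ in question.
The two facts above finish this case.

2. Let the first column $y_1\cdots y_h$ arrive on the arcs
$I_{k_1},\dots,I_{k_h}$. In the weight, its Lyndon factors are replaced by
the letters $a_{k_1}>\dots>a_{k_h}$. Consider a nonzero term other than the
one in the statement. Let $b$ be the least index such that $y_b\ne a_{k_b}$
or $y_b$ takes part in a nondiagonal crossing. Put $k=k_b$.

The points $y_b,y_{b+1},\dots$ lie above $p_k$ and cross only higher
punctures. Hence $s_1,\dots,s_{k-1}$ do not change, and $s_k$ changes only
through its collision with $y_b$.

The column begins with $a_{k_1}\cdots a_{k_{b-1}}$. Suppose these letters
are not its first $b-1$ Lyndon factors. Then the first factor that differs
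is a longer, hence larger, word beginning with the corresponding letter.
The weight drops at a Lyndon word larger than $a_k$, and we are done.

Otherwise the $b$th factor begins with $y_b$, and no multiplicity of a
Lyndon word larger than $a_k$ increases. Let $y'\supset y_b$ be the letter
of this point after its crossings. If $y'\not\subset a_k$, then $c_k$ drops
by (R2). If $y'\subset a_k$, then $y_b\subsetneq a_k$ by the choice of $b$.
So $y_b>a_k$, the $b$th factor is larger than $a_k$, and its multiplicity
drops. In both cases the weight decreases.
\end{proof}

\subsection{The homology}

\begin{prop}\label{tor}
We have $\Tor^A_{i,n}(Q,\kk)=0$ for $i>\sigma n+2^{r+1}$.
\end{prop}

\begin{proof}
By Proposition~\ref{filter}, it is enough to treat the associated graded
complex. It is a direct sum, over $s$, of the bar constructions of modules
$Q_s$ over an algebra $\bar A$.

The algebra $\bar A$ has the words as a basis, and the product of $v$ and
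$w$ is a multiple of $v*w$. Extend $\omega$ bimultiplicatively to words.
For a Lyndon word $l$,
\[
l^i\cdot l^h=\binom{i+h}{i}_{\omega(l,l)}l^{i+h},
\]
with a Gaussian binomial coefficient. Two words with no common Lyndon factor
have a nonzero product, and they commute up to a bicharacter of the
multiplicities of their factors.

Hence $\bar A$ is a twisted tensor product of the following subalgebras.
One is $\bar A'$, spanned by the words all of whose factors have length at
least two. The others are the $\bar A_a$, spanned by the powers of a letter
$a$. As $\kk$ has characteristic zero, $\bar A_a=\kk[x]$ if $\omega_a=1$.
If $\omega_a$ has order $h\ge2$, then
\[
\bar A_a=\kk[x]/(x^h)\otimes\kk[y],\qquad \abs x=1,\quad\abs y=h.
\]

Let $G\subset\bar A$ be the subalgebra spanned by the words in which every
critical letter has even multiplicity as a Lyndon factor. Then $\bar A$ is
a free left $G$-module on the strictly decreasing words in critical
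letters. By Proposition~\ref{filter}, these words carry $(\emptyset,s)$ to
a basis of $Q_s$, and all other words annihilate it. Thus
$Q_s\cong\kk\otimes_G\bar A$, and
\[
\Tor^{\bar A}(Q_s,\kk)=\Tor^G(\kk,\kk).
\]

For a tensor product twisted by a bicharacter, the tensor product of minimal
resolutions of $\kk$ is a minimal resolution, see \cite{bo}. So we may
examine the factors of $G$ one at a time.
\begin{itemize}
\item
The algebra $\bar A'$, and the algebra $\kk[y]$ of a critical letter, have
no elements of length one. Their $\Tor_{i,n}$ vanishes for $i>n/2$.
\item
For $\kk[x]$ it vanishes for $i>1$.
\item
For $\kk[x]/(x^h)$ with $h\ge3$, it lies in the bidegrees $(2b,hb)$ and
$(2b+1,hb+1)$. The factor $\kk[y]$ contributes $(0,0)$ and $(1,h)$. So here
$i\le2n/h+1$.
\end{itemize}
The order $h=3$ can occur only if $3\mid m$, so $2/h\le\sigma$. There are
$2^{r+1}$ letters, and the proposition follows.
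\end{proof}

\begin{proof}[Proof of Theorem~\ref{vanishing}]
By Proposition~\ref{tor}, a stratum of Section~\ref{slits} with $h$ points
on the slits has no cohomology above degree
$h+(1+\sigma)(n-h)+2^{r+1}$. This gives the vanishing.

There are $\binom{h+N}{N}$ such strata. Each has at most $2^{N+n-h}$ cells,
and $\LL$ has rank at most $2^{(r+1)n+rN}$. Summing over $h$ gives the bound
on the dimension.
\end{proof}

\section{Action of Frobenius}

\subsection{Good reduction}\label{good}
The ordered cover of $C_n$ is the complement of a relative normal crossing
divisor in a smooth proper $R$-scheme. This scheme is the fiber of
$\overline{\mathcal M}_{0,n+N+2}\to\overline{\mathcal M}_{0,N+2}$ over
$P\cup\{\infty\}$. Since $K$ has characteristic zero, lisse sheaves on this
cover are tame along the boundary. Their compactly supported cohomology is
therefore the same on the two geometric fibers, compatibly with $\Fr$
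\cite[XIII, 2.1.11]{sga7}. Take invariants of the symmetric group. We find
that the coefficient of $u^n\prod_j(-z_j)^{d_j}$ in $Z_\tau$ is the
alternating trace of $\Fr$ on the part of degree $d$ of
$H_c^\bullet(C_{n,\bar K},L_\tau)$.

In characteristic $p$, the sheaf $V_0$ has weight zero. For $j\ge1$, the
eigenvalues on $V_j$ have weight at most one by Weil's theorem, apart from
at most $N+1$ eigenvalues of weight two that come from the $*$-points.
Deligne's theorem \cite[3.3.4]{weil2} says that $H^i_c$ of a mixed sheaf of
weights at most $w$ has weights at most $w+i$. So the eigenvalues of $\Fr$
on the part of degree $d$ of $H^i_c(C_{n,\bar K},L_\tau)$ have absolute
value at most
\begin{equation}\label{weights}
Cq^{(i+d_1+\dots+d_r)/2}.
\end{equation}

\subsection{An algebraic model of the boundary}\label{xi}
Fix $\tau$. Let $U_n$ be the $K$-variety of monic squarefree polynomials of
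degree $n$ whose only zeros in $P$ are among the $p_k$ with $k$ resonant.
The complement of $C_n$ in $U_n$ is a normal crossing divisor. Its strata
are copies of $C_{n-\abs S}$, indexed by the nonempty sets $S$ of resonant
indices.

The direct image of $L_\tau$ to $U_n$ is lisse on each stratum. On the
stratum $\{k\}$ it contains $L^{(k)}$ as a lisse subsheaf, and
\eqref{kappa} holds there. Both statements can be read at the generic
point, because the stratum is normal. Let $\FF$ be the subsheaf of sections
that lie in $L^{(k)}$ along each stratum $\{k\}$. It is defined over $K$,
and its stalk on the stratum $S$ is $\bigcap_{k\in S}L^{(k)}$. By the last
paragraph of Section~\ref{coll}, its restriction to the stratum
$S=\{k_1<k_2<\cdots\}$ is
\begin{equation}\label{strata}
L_{\tau^{k_1k_2\cdots}}\otimes\kappa_{k_1}(\tau)\otimes
\kappa_{k_2}(\tau^{k_1})\otimes\cdots .
\end{equation}

Let $\iota\colon\PP^1\setminus\{0\}\to\PP^1$ be the inclusion and $\delta$
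the skyscraper sheaf at $0$. Since $\iota_!\kk(1)$ has no cohomology on
$\mathbb A^1$, we have, over $K$ and over $\bar K$,
\[
\operatorname{Hom}(\delta(-1)[-2],\iota_!\kk)
=H^2_{\{0\}}(\mathbb A^1,\iota_!\kk(1))=H^1(\mathbb G_m,\kk(1)).
\]
Let $\Xi$ be the cone of the morphism given by the Kummer class of the
coordinate. It is constant away from $0$, and its stalk at $0$ is
$\kk(-1)[-1]$.

Define $\epsilon_k\colon U_n\to\PP^1$ by
$\epsilon_k(D)=-D(p_k)/D'(p_k)$. This is a morphism because $D$ is
squarefree. Set
\[
\mathcal K=\FF\otimes\bigotimes_{k\text{ resonant}}\epsilon_k^*\Xi .
\]

\begin{prop}\label{retract}
The graded vector space $H_c^\bullet(U_{n,\bar K},\mathcal K)$ is isomorphic
to a direct summand of $H_c^\bullet(B_n,\LL)$.
\end{prop}

\begin{proof}
Consider the open subsets $B^-\subset B_n\subset B^+$ of $\widetilde C_n$
defined as follows. In $B^-$ the nonresonant circles are vacant. In $B^+$
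their forbidden directions are allowed. The strata of $B^+\setminus B^-$
are fibered in circles on which $\LL$ has scalar monodromy different from
$1$. So $H_c^\bullet(B^-,\LL)\to H_c^\bullet(B^+,\LL)$ is an isomorphism.
It factors through $H_c^\bullet(B_n,\LL)$, and so it remains to identify
$H_c^\bullet(B^-,\LL)$.

Let $\beta\colon Y\to\PP^1(\nc)$ be the oriented real blow-up at $0$ with
the forbidden direction removed. Then $R\beta_!\kk$ is the cone of a
morphism $\delta[-2]\to\iota_!\kk$. This morphism is not zero, since
$H_c^\bullet(\beta^{-1}(\nc))$ has total dimension one and not three. The
space of such morphisms is one-dimensional, so $R\beta_!\kk\cong\Xi$.

If $D$ has a root $p_k+\epsilon$ near $p_k$, then $\epsilon_k(D)/\epsilon$
tends to $1$ as $\epsilon\to0$. Hence $B^-\to U_n(\nc)$ is the pullback of a
product of copies of $\beta$ along the $\epsilon_k$. The sheaf $\LL$ on
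$B^-$ is the pullback of $\FF$. By base change, the K\"unneth formula, and
the projection formula,
$H_c^\bullet(B^-,\LL)=H_c^\bullet(U_n(\nc),\mathcal K)$. The comparison
theorem for \'etale cohomology completes the proof.
\end{proof}

\subsection{Meromorphic continuation}
Put
\[
x_j=q^{1/2}z_j,\qquad\norm z=\prod_{j=1}^r\max(1,\abs{x_j}),\qquad
\rho=2^{-r-2}q^{-\theta}.
\]

\begin{thm}\label{cont}
There are polynomials $F_1,\dots,F_N$ in one variable, with $F_k(0)=1$, such
that $Z_\tau\prod_kF_k(uz_{a_k})$ is holomorphic for
$\abs u\max(1,\abs{z_0})\norm z<\rho$, for every type $\tau$.
\end{thm}

\begin{proof}
Regard $\mathbf Z=(Z_\tau)$ as a vector indexed by the finite set of types.
Define constant matrices $T_k$ by
\[
(T_k\mathbf Z)_\tau=(-1)^{\abs{a_k}}q\,\kappa_k(\tau)(\Fr)\,Z_{\tau^k}
\]
if $k$ is resonant for $\tau$, and $(T_k\mathbf Z)_\tau=0$ otherwise. Let
\[
\mathbf Y=(1-uz_{a_1}T_1)\cdots(1-uz_{a_N}T_N)\,\mathbf Z .
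\]

On the stratum $S$, the complex $\mathcal K$ is the sheaf \eqref{strata}
twisted by $(-\abs S)[-\abs S]$. Consider the spectral sequence of the
stratification, on which $\Fr$ acts. With Section~\ref{good}, it shows that
the coefficient of $u^n\prod_j(-z_j)^{d_j}$ in $Y_\tau$ is the alternating
trace of $\Fr$ on the part of degree $d$ of
$H_c^\bullet(U_{n,\bar K},\mathcal K)$. It also shows that the eigenvalues
there satisfy \eqref{weights}, with a larger $C$.

We have $d_j\le n+N$ and $1+\sigma=2\theta$. By Proposition~\ref{retract}
and Theorem~\ref{vanishing}, the coefficient of $u^n$ in $Y_\tau$ is
therefore bounded by
\[
C2^{(r+2)n}q^{\theta n}\bigl(\max(1,\abs{z_0})\norm z\bigr)^{n+N}.
\]
So $\mathbf Y$ is holomorphic in the stated region. Take
$F_k(v)=\det(1-vT_k)$.
\end{proof}

From now on $z=(z_1,\dots,z_r)$. Let $S_n(z)$ be the moment in the case of
$\HH_n$, and $n$ times the moment in the case of $\Pri_n$. Put
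$Z(u,z)=\sum_{n\ge1}S_n(z)u^n$ and
\[
\Delta(z)=\prod_{j=1}^r\bigl((1-z_j^m)(1-q^mz_j^m)\bigr)^{N+1}.
\]

\begin{crl}\label{poles}
There are polynomials $F_J$ with $F_J(0)=1$, indexed by the admissible sets,
such that $\Delta Z\prod_JF_J(uz_J)$ is holomorphic in
$\Omega=\{\abs u\norm z<\rho\}$.
\end{crl}

\begin{proof}
Consider the series
\[
\widehat Z=\sum_{n\ge1}u^n\sum_{D\in\HH_n}\
\prod_{\pi\mid D}(1-z_0^{\deg\pi})\prod_{j=1}^rL(z_j,\chi_{j,D}).
\]
Write $D=D_1E$, where $E$ collects the roots in $P$, and apply \eqref{det} to
$D_1$. For fixed $E$, the quotient of $\Delta$ by the product of all the extra
factors in \eqref{det} is a polynomial in $z$ and the values $\chi(D_1(p))$.
Thus $\Delta\widehat Z$ is a combination of the $Z_\tau$ with polynomial
coefficients, up to a polynomial that accounts for $D=1$. So the conclusion
of Theorem~\ref{cont} holds for it.

For $\HH_n$, set $z_0=0$. The factors $F_k$ with $0\in a_k$ become $1$. For
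$\Pri_n$, note that at $z_0=1$ we have $\widehat Z=0$ and
$-\partial\widehat Z/\partial z_0=Z$. So we differentiate at $z_0=1$.
\end{proof}

\section{The main terms}

\subsection{Root numbers}
Fix a nontrivial additive character $\psi$ of $\Fq$, and let $g_j$ be the
Gauss sum of $\chi_j$. The following computation is classical.

\begin{lm}\label{root}
For $D\in\HH_n$ we have $w_j(D)=b_j(n)\,g_j^n\,\mu(D)\,\chi_j(\Disc D)$, where
$\mu$ is the M\"obius function and $b_j(n)$ depends only on $n$ modulo $4m$.
If $J$ is admissible, then $w_J$ is constant on $\DD_n$, and $w_J(n)$ is
$\prod_{j\in J}g_j^n$ times a function of $n$ modulo $4m$.
\end{lm}

\begin{proof}
Let $\operatorname{N}$ and $\operatorname{Tr}$ be the norm and trace of
$\Fq[t]/(D)$. For monic $f$ of degree $n-1$ we have
$\Res(f,D)=\operatorname{N}f$. These $f$ are exactly the residues with
$\operatorname{Tr}(f/D')=1$. Detecting this condition with $\psi$, we get
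\[
w_j(D)=\chi_j(\operatorname{N}D')\cdot
\frac1q\sum_{c\ne0}\psi(-c)\bar\chi_j^{\,n}(c)\cdot
\sum_{v\bmod D}\chi_j(\operatorname{N}v)\psi(\operatorname{Tr}v).
\]
The last sum is $(-1)^n\mu(D)g_j^n$ by the Hasse--Davenport relation, and
$\operatorname{N}D'=(-1)^{n(n-1)/2}\Disc D$. This proves the formula.

By Pellet's formula, the quadratic character of $\Disc D$ is $(-1)^n\mu(D)$.
Also $\mu=-1$ on $\Pri_n$. The second statement follows.
\end{proof}

\subsection{Far from the critical torus}
Put $c=1-1/q$ for $\HH_n$ and $c=1$ for $\Pri_n$.

\begin{lm}\label{far}
Let $J$ be admissible. Suppose that $\abs{x_j}$ is sufficiently large for
$j\in J$ and sufficiently small for $j\notin J$. Then, locally uniformly in
$z$,
\[
S_n(z)=cq^nM_J(n;z)+O\bigl(q^{2n/3}\norm z^n\bigr).
\]
\end{lm}

\begin{proof}
Apply \eqref{fe} for $j\in J$. The factor $w_J(n)\prod_{j\in J}\gamma_j$ does
not depend on $D$ and is $O(\norm z^n)$. This reduces us to the case
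$J=\emptyset$, with other $e_j$ and with all $z_j$ small.

Expand the $L$-functions. A tuple $(f_1,\dots,f_r)$ contributes the sum over
$\DD_n$ of the Dirichlet character $\phi(D)=\prod_j\chi_{j,D}(f_j)$ modulo
$f=f_1\cdots f_r$. This character is principal exactly when
$\prod_jf_j^{e_j}$ is an $m$th power. We claim that the sum, multiplied by
$n$ in the case of $\Pri_n$, is
\[
[\phi\text{ is principal}]\;cq^n\prod_{\pi\mid f}\delta_\pi
+O\bigl(C^{\deg f}q^{2n/3}\bigr).
\]
For $\Pri_n$ this is Weil's bound. For $\HH_n$, integrate the generating
function $L(u,\phi)/L(u^2,\phi^2)$ over the circle $\abs u=q^{-2/3}$, where it
is $O(C^{\deg f})$. Its only pole inside is at $u=1/q$, for principal $\phi$.

For small $z_j$ the sum over all tuples converges, and the main terms add up
to $cq^n\EE(z)$.
\end{proof}

\subsection{Proof of Theorem~\ref{main}}
The hypothesis says that $q>2/\rho$. Choose $1<\eta<q^{1/6}$ with $\eta^r<2$
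and $q\eta^{-r}>2/\rho$. For admissible $J$, let $\Omega_J\subset\Omega$ be
given by $\abs{x_j}<\eta$ for $j\notin J$ and $\abs{x_j}>1/\eta$ for $j\in J$.
By Lemma~\ref{root}, the series
\[
Z_J=\sum_{n\ge1}cq^nM_J(n;z)u^n
\]
is meromorphic on $\Omega_J$. Its poles lie on hypersurfaces
$uz_J=\text{const}\ne0$ and on hypersurfaces that do not involve $u$.

1. \emph{The function $Z-Z_J$ has no pole along any hypersurface
$uz_J=v\ne0$ in $\Omega_J$.} On this hypersurface,
\[
\abs u\norm z=\abs v\,q^{\abs J/2}\prod_{j\notin J}\max(1,\abs{x_j})
\prod_{j\in J}\max(1,1/\abs{x_j}).
\]
So its intersection with $\Omega_J$ is stable under rotating the $x_j$,
decreasing $\abs{x_j}$ for $j\notin J$, and increasing $\abs{x_j}$ for
$j\in J$. If it is not empty, it is therefore connected and reaches the region
of Lemma~\ref{far}. There $Z-Z_J$ is holomorphic, because $\rho<q^{-2/3}$.

2. Let $\mathcal A=\{1/\eta<\abs{x_j}<\eta\text{ for all }j\}$. Then
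$\{\abs u\le\rho/2\}\times\mathcal A$ lies in every $\Omega_J$. On
$\mathcal A$, the polynomial $\Delta$ has no zeros and the $\gamma_j$ have no
poles. Let $\Pi(z)$ be a nonzero polynomial that clears the poles of all the
$\EE_J$ on $\mathcal A$.

Hypersurfaces $uz_J=v$ with different $J$ are distinct. So
Corollary~\ref{poles} and Step~1 show that $\Pi\cdot(Z-\sum_JZ_J)$ is
holomorphic near $\{\abs u\le\rho/2\}\times\mathcal A$. By Cauchy's
inequality, locally uniformly on $\mathcal A$,
\begin{equation}\label{almost}
\Pi(z)\bigl(S_n(z)-cq^nM(n;z)\bigr)=O\bigl((2/\rho)^n\bigr).
\end{equation}

3. \emph{The function $M(n;z)$ is holomorphic on $\mathcal A$.} Take a smooth
point of the zero set of $\Pi$, and let $h$ be the order of vanishing of $\Pi$
there. Evaluate at this point a derivative of $\Pi q^nM(n;z)$ of order less
than $h$. The same derivative of $\Pi S_n$ vanishes, so by \eqref{almost} the
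result is $O((2/\rho)^n)$.

On the other hand, by Lemma~\ref{root} it is an exponential polynomial in $n$.
All its bases have absolute value at least $q\eta^{-r}>2/\rho$. Hence it is
zero for every $n$. Thus $M(n;z)$ is holomorphic outside codimension two, and
therefore everywhere on $\mathcal A$.

4. Multiplication by $\Pi$ is injective and has closed image in the Fr\'echet
space of holomorphic functions on $\mathcal A$. By the open mapping theorem we
may cancel $\Pi$ in \eqref{almost}. Thus, uniformly on the torus,
\[
S_n(z)=cq^nM(n;z)+O\bigl(2^{(r+3)n}q^{\theta n}\bigr).
\]
For $\HH_n$ this is the theorem, since $\abs{\HH_n}=cq^n$ for $n\ge2$.

For $\Pri_n$ we have $n\abs{\Pri_n}=q^n+O(q^{n/2})$. Each $L$-factor is at
most $2^n$ on the torus, so the last display gives $M(n;z)=O(2^{rn})$. We may
therefore replace $q^n$ by $n\abs{\Pri_n}$ and divide by $n$. \qed

\begin{quest}
In the proof of Proposition~\ref{tor}, the slope $2/3$ comes from letters with
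$\omega_a$ of order three. Lyndon words of length $h$ suggest terms of size
$q^{n(1/2+1/2h)}$, as in the conjecture of \cite{dt}. Can these terms be
isolated by letting several points collide with one puncture?
\end{quest}

\begin{thebibliography}{99}

\bibitem{ajs} J. C. Andrade, H. Jung, and A. Shamesaldeen, \emph{The integral
moments and ratios of quadratic Dirichlet $L$-functions over monic irreducible
polynomials in $\mathbb F_q[T]$}, Ramanujan J. \textbf{56} (2021).

\bibitem{ak1} J. C. Andrade and J. P. Keating, \emph{Mean value theorems for
$L$-functions over prime polynomials for the rational function field}, Acta
Arith. \textbf{161} (2013).

\bibitem{ak2} J. C. Andrade and J. P. Keating, \emph{Conjectures for the
integral moments and ratios of $L$-functions over function fields}, J. Number
Theory \textbf{142} (2014).

\bibitem{beil} A. Beilinson, \emph{How to glue perverse sheaves}, Lecture Notes
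in Math., vol. 1289, Springer, 1987.

\bibitem{bo} P. A. Bergh and S. Oppermann, \emph{Cohomology of twisted tensor
products}, J. Algebra \textbf{320} (2008).

\bibitem{bdpw} J. Bergstr\"om, A. Diaconu, D. Petersen, and C. Westerland,
\emph{Hyperelliptic curves, the scanning map, and moments of families of
quadratic $L$-functions}, arXiv:2302.07664.

\bibitem{bf} H. M. Bui and A. Florea, \emph{Moments of Dirichlet $L$-functions
with prime conductors over function fields}, Finite Fields Appl. \textbf{64}
(2020).

\bibitem{cfkrs} J. B. Conrey, D. W. Farmer, J. P. Keating, M. O. Rubinstein, and
N. C. Snaith, \emph{Integral moments of $L$-functions}, Proc. London Math. Soc.
\textbf{91} (2005).

\bibitem{dfl} C. David, A. Florea, and M. Lal\'in, \emph{The mean values of cubic
$L$-functions over function fields}, Algebra Number Theory \textbf{16} (2022).

\bibitem{sga45} P. Deligne, \emph{Cohomologie \'etale} (SGA $4\frac12$), Lecture
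Notes in Math., vol. 569, Springer, 1977.

\bibitem{weil2} P. Deligne, \emph{La conjecture de Weil. II}, Publ. Math. IH\'ES
\textbf{52} (1980).

\bibitem{sga7} P. Deligne and N. Katz, \emph{Groupes de monodromie en g\'eom\'etrie
alg\'ebrique} (SGA 7 II), Lecture Notes in Math., vol. 340, Springer, 1973.

\bibitem{diaconu} A. Diaconu, \emph{On the third moment of $L(\frac12,\chi_d)$ I:
the rational function field case}, J. Number Theory \textbf{198} (2019).

\bibitem{dgh} A. Diaconu, D. Goldfeld, and J. Hoffstein, \emph{Multiple Dirichlet
series and moments of zeta and $L$-functions}, Compositio Math. \textbf{139}
(2003).

\bibitem{dt} A. Diaconu and H. Twiss, \emph{Secondary terms in the asymptotics of
moments of $L$-functions}, J. Number Theory \textbf{252} (2023).

\bibitem{etw} J. S. Ellenberg, T. Tran, and C. Westerland,
\emph{Fox--Neuwirth--Fuks cells, quantum shuffle algebras, and Malle's conjecture
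for function fields}, arXiv:1701.04541.

\bibitem{florea} A. Florea, \emph{The fourth moment of quadratic Dirichlet
$L$-functions over function fields}, Geom. Funct. Anal. \textbf{27} (2017).

\bibitem{fn} R. Fox and L. Neuwirth, \emph{The braid groups}, Math. Scand.
\textbf{10} (1962).

\bibitem{fuks} D. B. Fuks, \emph{Cohomologies of the braid groups mod $2$}, Funct.
Anal. Appl. \textbf{4} (1970).

\bibitem{hoang} A. T. N. Hoang, \emph{Fox--Neuwirth cells, quantum shuffle
algebras, and character sums of the resultant}, preprint.

\bibitem{leclerc} B. Leclerc, \emph{Dual canonical bases, quantum shuffles and
$q$-characters}, Math. Z. \textbf{246} (2004).

\bibitem{ma} Z. Y. Ma, \emph{Optimal homological vanishing and the average of
character sums}, preprint.

\bibitem{mpprw} J. Miller, P. Patzt, D. Petersen, and O. Randal-Williams,
\emph{Uniform twisted homological stability}, arXiv:2402.00354.

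\bibitem{reut} C. Reutenauer, \emph{Free Lie algebras}, Oxford University Press,
1993.

\bibitem{sawin} W. Sawin, \emph{Square-root cancellation for sums of factorization
functions over short intervals in function fields}, Duke Math. J. \textbf{170}
(2021).

\bibitem{ufer} S. Ufer, \emph{PBW bases for a class of braided Hopf algebras}, J.
Algebra \textbf{280} (2004).

\bibitem{vor} A. A. Voronov, \emph{Homotopy Gerstenhaber algebras}, Conf\'erence
Mosh\'e Flato 1999, vol. 2, Kluwer, 2000, pp. 307--331.

\end{thebibliography}

\end{document}
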